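\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ide}{\mathrm{id}}
\newcommand{\Ktop}{K_{\mathrm{top}}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\st}{\mathrm{st}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm2}{Theorem}
\newtheorem{quest2}{Question}
\theoremstyle{definition}
\newtheorem*{convention}{Conventions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Integral Hodge classes on varieties of K3$^{[n]}$ type]
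{Integral Hodge classes of degree four on hyperK\"ahler varieties of K3$^{[n]}$ type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integral Hodge conjecture is known for curve classes on hyperK\"ahler varieties of K3$^{[n]}$ type. In this paper, we turn to cycles of codimension $2$ on those varieties that have no real multiplication; they include the very general member of every locally complete polarized family. First we prove the integral Hodge conjecture, in all degrees, for such fourfolds. Second, in arbitrary dimension, we show that the algebraic classes have index at most $2$ among the integral Hodge classes of degree $4$, and we identify the one class that may fail to be algebraic.
\end{abstract}

\maketitle

\section*{Introduction}

The counterexamples of Atiyah--Hirzebruch \cite{AH} and Koll\'ar \cite{Ko} raised the problem of deciding on which varieties the Hodge conjecture survives with integer coefficients. When the canonical bundle is trivial, both answers occur. The integral statement holds for Calabi--Yau threefolds \cite{Vo, To}, and it fails for very general principally polarized abelian varieties of dimension at least $4$ \cite{EGS}. We study this problem for hyperK\"ahler varieties of K3$^{[n]}$ type, that is, for projective deformations of the Hilbert scheme of $n\ge 2$ points on a K3 surface.
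\medskip

For a smooth projective complex variety $X$, we write $Z^{2i}(X)$ for the group of Hodge classes in $H^{2i}(X,\Z)$ modulo the classes of algebraic cycles with integer coefficients.

\subsection{The integral Hodge conjecture for fourfolds}

\begin{quest2}[Integral Hodge conjecture]
Let $X$ be a hyperK\"ahler fourfold of K3$^{[2]}$ type. Does $Z^{2i}(X)$ vanish for all $i$\,?
\end{quest2}

The case $i=1$ is the Lefschetz theorem, and the case $i=3$ is due to Mongardi and Ottem \cite{MO}, so the question is about the middle cohomology. There, divisors and Chern classes do not suffice even for a very general polarized $X$. Shen \cite{Sh} computed the lattice of integral Hodge classes in that case: it contains $c_2(X)/3$, and it contains $h^2/8+c_2(X)/24$ when the polarization $h$ has divisibility $2$. He deduced a positive answer for the variety of lines on a very general cubic fourfold. The lattice was also determined for Hilbert squares of general K3 surfaces by Novario \cite{No}. For certain other degrees of polarization, the required cycles can be read off from Ferretti's work on double EPW sextics \cite{Fe}, or from the Chern classes of O'Grady's modular bundles \cite{OG3}.

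We say that $X$ has \emph{no real multiplication} if every self-adjoint Hodge endomorphism of the transcendental part of $H^2(X,\QQ)$ is a scalar. This holds for the very general member of every locally complete polarized or lattice-polarized family. The following result answers the question for all these fourfolds at once.

\begin{thm2}\label{thm:four}
Let $X$ be a hyperK\"ahler fourfold of K3$^{[2]}$ type. Every class in $H^*(X,\Z)$ that is a polynomial with rational coefficients in divisor classes and Chern classes is algebraic. If $X$ has no real multiplication, then $Z^{2i}(X)=0$ for all $i$.
\end{thm2}

Real multiplication produces further Hodge classes of degree $4$, about which we prove nothing. For eight values of the Picard number it cannot occur (Corollary~\ref{cor:picard}).

\subsection{Codimension-$2$ cycles in higher dimension}

Let $q\in\Sym^2H^2(X,\QQ)$ denote the dual of the Beauville--Bogomolov form. In any dimension, the integral Hodge conjecture in degree $4$ comes down to a single class.

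\begin{thm2}\label{thm:n}
Let $X$ be a hyperK\"ahler variety of K3$^{[n]}$ type with no real multiplication. Then
\[ \mu:=\tfrac12\,c_2(X)-(n-1)\,q \]
is an integral Hodge class, $2\mu$ is algebraic, and $Z^4(X)$ is generated by $\mu$. In particular $Z^4(X)$ has order at most $2$. It vanishes if $n\le 3$, and it vanishes if $X$ is a fine moduli space of stable sheaves on a K3 surface.
\end{thm2}

Thus the Hodge conjecture in degree $4$ holds for $X$ with coefficients in $\Z[1/2]$, whatever the dimension and the degree of the polarization. We do not decide whether $\mu$ is algebraic in the remaining cases.

The proofs rely on two theorems of Markman, on integral generators of cohomology \cite{M1} and on a twisted sheaf on $X\times X$ \cite{M3}. We use that sheaf to transform the curves provided by \cite{MO}. This shows that every Hodge class in the Mukai lattice of $X$ is realized, up to degree $4$, by twisted sheaves on $X$ (Proposition~\ref{prop:realize}). Suitable tensor products of these are untwisted, and a lattice computation shows that their second Chern classes suffice (Proposition~\ref{prop:lattice}). The idea of reaching integral cycles through the Mukai lattice is modelled on the treatment of cubic and Gushel--Mukai fourfolds by Perry \cite{Pe}; see also \cite{MO} for cubic fourfolds. The use of Markman's sheaf as a substitute for a K3 surface goes back to Markman and Mehrotra \cite{MM}.

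In \S\ref{S:applications} we give explicit generators in the case of fourfolds, and a consequence for unramified cohomology.

\begin{convention}
Varieties are complex and projective. A cohomology class is \emph{algebraic} if it is the class of a cycle with integer coefficients. We write $\Ktop$ for even topological $K$-theory. For a lattice $\Lambda$ with dual $\Lambda^\vee\subset\Lambda_\QQ$, the group $\Sym^2\Lambda\subset\Sym^2\Lambda_\QQ$ is generated by the products of two elements of $\Lambda$. Equivalently, it is the group of integer-valued quadratic forms on $\Lambda^\vee$.
\end{convention}

\section{Twisted sheaves on varieties of K3$^{[n]}$ type}

\subsection{Moduli spaces of sheaves and their cohomology}\label{S:moduli}

Let $S$ be a K3 surface. The \emph{Mukai lattice} $\tL=\Ktop(S)$, with the pairing $(x,y)=-\chi(x^\vee y)$, is even and unimodular of rank $24$. Fix a basis $(x_i)$ of $\tL$, and let $(x^i)$ be the dual basis.

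By a \emph{moduli space} we mean a moduli space $M$ of sheaves on $S$, stable for a generic polarization, whose class $v\in\tL$ is primitive with
\[ (v,v)=m:=2n-2 . \]
There is a universal class $U\in\Ktop(S\times M)$. It is the class of a universal sheaf when $M$ is fine, and in general it is obtained by topologically untwisting a twisted universal sheaf \cite[\S3]{M1}. For $x\in\tL$, put
\[ e_x:=-p_{M!}\bigl(p_S^*x^\vee\cdot U\bigr)\ \in\ \Ktop(M). \]
This class is additive in $x$, its rank is $r(x):=(x,v)$, and $U=\sum_i x_i\boxtimes e_{x^i}$.

\begin{theorem}\label{thm:known}
Let $M$ be a moduli space of dimension $2n\ge4$.
\begin{enumerate}[(i)]
\item The map $x\mapsto c_1(e_x)$ is an isometry from $\Lambda:=v^\perp$ onto $H^2(M,\Z)$.
\item The ring $H^*(M,\Z)$ is torsion-free, and it is generated by the Chern classes of the $e_x$.
\item The Betti number $b_4(M)$ is $276$ for $n=2$, $299$ for $n=3$, and $300$ for $n\ge4$.
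\item We have $c_2(M)=\frac65q$ for $n=2$, and $c_2(M)=\frac43q$ for $n=3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Item (i) is due to O'Grady and Yoshioka \cite{OG1, Yo}, item (ii) is \cite[Theorem~1]{M1}, and item (iii) follows from G\"ottsche's formula \cite{Go}. For (iv), see \cite{OG2} and \cite{HHT}.
\end{proof}

We identify $\Lambda$ with $H^2(M,\Z)$ by (i), and $\Lambda^\vee$ with $H_2(M,\Z)$. Let
\[ \theta(x):=x-\frac{r(x)}{m}\,v \]
be the orthogonal projection to $\Lambda_\QQ$. By unimodularity, $\theta$ induces an isomorphism $\tL/\Z v\cong\Lambda^\vee$, and there is $b\in\tL$ with $r(b)=1$. Modifying $b$ by an element of $\Lambda$, we arrange that $c_1(e_b)=0$. Set $B:=-\theta(b)\in\Lambda^\vee$. Then
\begin{equation}\label{eq:c}
c(x):=c_1(e_x)=x-r(x)b=\theta(x)+r(x)B\ \in\ \Lambda .
\end{equation}
Note that $B$ generates $\Lambda^\vee/\Lambda\cong\Z/m$, and that $c(v)=mB$. Finally, we define a linear map $\kappa\colon\tL_\QQ\to H^4(M,\QQ)$ by
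\begin{equation}\label{eq:kappa}
\ch(e_x)\,e^{-B}=r(x)+\theta(x)+\kappa(x)+(\hbox{terms of degree}\ge6).
\end{equation}

\subsection{Markman's sheaf}

Let $Y$ be a smooth variety with $H^3(Y,\Z)=0$, and let $\alpha$ be a cocycle representing a torsion class in $H^2(Y,\OO_Y^*)$. There is a non-zero $\alpha$-twisted vector bundle on $Y$ \cite{dJ}. Hence $\alpha$-twisted coherent sheaves are algebraic and have finite locally free resolutions. We denote their Grothendieck group by $K(Y,\alpha)$.

As $H^3(Y,\Z)=0$, we can choose an $\alpha$-twisted topological line bundle. Tensoring with its inverse gives a homomorphism $K(Y,\alpha)\to\Ktop(Y)$, through which we define Chern characters; compare \cite{HS}. For the powers of $\alpha$ we use the powers of the same line bundle. The construction is then compatible with tensor products, duals and determinants.

On $M\times M$, let $E_M$ be the relative $\mathcal{E}xt^1$ sheaf of the two twisted universal sheaves. Away from the diagonal the other relative $\mathcal{E}xt$ sheaves vanish. There $E_M$ is locally free of rank $m$, and its topological class is the restriction of
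\[ \varepsilon:=\sum_i e_{x^i}^\vee\boxtimes e_{x_i}\ \in\ \Ktop(M\times M). \]

\begin{theorem}[Markman \cite{M3}]\label{thm:markman}
Let $X$ be a hyperK\"ahler variety of K3$^{[n]}$ type. There exist a moduli space $M$, a diffeomorphism $X\cong M$ induced by a deformation, torsion cocycles $\alpha',\alpha$ on $X$, and an $(\alpha'\boxtimes\alpha)$-twisted coherent sheaf $E$ on $X\times X$ with the following property. Away from the diagonal, $E$ is locally free of rank $m$ and, for a suitable choice of twisted topological line bundles, its topological class is $\varepsilon$.
\end{theorem}

\begin{proof}
The main result of \cite{M3} provides a twisted reflexive sheaf $E$ on $X\times X$, locally free off the diagonal. It is obtained by deforming $(M\times M,\mathcal{E}nd(E_M))$ to $(X\times X,\mathcal{E}nd(E))$ along a chain of twistor lines joining $M$ to $X$. Off the diagonal this is a deformation of Azumaya algebras, so the topological type of the projective bundle does not change.

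The twist of $E$ is killed by $m$, since $\det E$ is a line bundle twisted by its $m$-th power. It has the form $\alpha'\boxtimes\alpha$ by the exponential sequence and the K\"unneth formula, as $X$ has no odd cohomology. Finally, two topological vector bundles with the same projectivization differ by a line bundle. On the complement of the diagonal this line bundle is an exterior product, and we absorb it in the choice of twisted topological line bundles.
\end{proof}

From now on we fix $X$ and these data, and we transport the notation of \S\ref{S:moduli} to $X$. If $X$ is itself a moduli space, we take $M=X$ and $E=E_M$. The diagonal has real codimension $4n\ge8$, so
\begin{equation}\label{eq:E}
\ch(E)=\ch(\varepsilon)\quad\hbox{in degrees}\le6 .
\end{equation}
We extend the Hodge structure of $\Lambda=H^2(X,\Z)$ to $\tL$ by declaring $v$ to be of type $(1,1)$. Let $N\subset\tL$ be the lattice of Hodge classes. Then $\NS:=N\cap\Lambda$ is the N\'eron--Severi lattice of $X$, and $T:=N^\perp\subset\Lambda$ is its transcendental lattice. The rank of $T$ is at least $2$.

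\begin{lemma}\label{lem:kappa}
The map $\kappa\colon\tL_\QQ(-1)\to H^4(X,\QQ)$ is a morphism of Hodge structures, and
\begin{equation}\label{eq:c2}
c_2(X)=q-2\kappa(v).
\end{equation}
If $n=2$, then $\kappa(x)=-r(x)\,q/20$ for all $x$.
\end{lemma}

\begin{proof}
Consider the class
\[ \ch(\varepsilon)\,e^{p_1^*B-p_2^*B}
=\sum_i\bigl(r(x^i)-\theta(x^i)+\kappa(x^i)-\cdots\bigr)\otimes\bigl(r(x_i)+\theta(x_i)+\kappa(x_i)+\cdots\bigr). \]
Since $\sum_i r(x^i)x_i=v$ and $\theta(v)=0$, it has no term of degree $2$. By \eqref{eq:E}, it therefore agrees in degrees $\le6$ with $\ch(E)e^{-c_1(E)/m}$. The latter consists of Hodge classes, because its $m$-th power is the Chern character of the untwisted class $[E]^{m}\cdot[\det E]^{-1}$. The K\"unneth components in $H^0\otimes H^4$ and in $H^2\otimes H^4$ are
\[ 1\otimes\kappa(v)\qquad\hbox{and}\qquad-\sum_i\theta(x^i)\otimes\kappa(x_i). \]
The second one corresponds to the map $-\kappa|_\Lambda$. This proves the first assertion.

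Relation \eqref{eq:c2} is from \cite{M3}. It follows by restricting the displayed class to the diagonal, where $\varepsilon$ restricts to $[T_M]-2$.

If $n=2$, then $E$ has rank $2$, so the degree-$6$ part of $\ch(E)e^{-c_1(E)/2}$ vanishes off the diagonal, and hence everywhere. Thus $\kappa|_\Lambda=0$. Moreover $\kappa(v)=-q/10$ by \eqref{eq:c2} and Theorem~\ref{thm:known}(iv).
\end{proof}

\subsection{From curves to twisted sheaves}

\begin{theorem}[Mongardi--Ottem \cite{MO}]\label{thm:MO}
On a hyperK\"ahler variety $X$ of K3$^{[n]}$ type, every Hodge class in $H_2(X,\Z)$ is an integral combination of classes of curves.
\end{theorem}

The next proposition is the source of our algebraic cycles.

\begin{proposition}\label{prop:realize}
For every $x\in N$ there is $G_x\in K(X,\alpha)$ such that $\ch(G_x)=\ch(e_x)$ in degrees $\le4$.
\end{proposition}

\begin{proof}
The classes $x\in\tL$ with this property form a subgroup. It contains $v$: take the derived restriction of $E$ to $\{\mathrm{pt}\}\times X$ and use \eqref{eq:E}.

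Let $j\colon C\to X$ be the normalization of an irreducible curve. Since $H^2(C,\OO_C^*)=0$, there is a $(j^*\alpha')^{-1}$-twisted line bundle $P$ on $C$. Put
\[ G:=\bigl[Rp_{X*}\bigl(L(j\times\ide)^*E\otimes p_C^*P\bigr)\bigr]\ \in\ K(X,\alpha). \]
The Grothendieck--Riemann--Roch formula reads
\[ \ch(G)=p_{X*}\bigl((j\times\ide)^*\ch(E)\cdot p_C^*(\ch(P)\td(C))\bigr). \]
To reduce it to the untwisted formula, tensor with the dual of a non-zero $\alpha$-twisted vector bundle on $X$, whose Chern character is invertible.

The terms of degree $\le4$ in $\ch(G)$ only involve the terms of degree $\le6$ in $\ch(E)$. By \eqref{eq:E}, they agree with those of $\ch(e_{x_C})$, where
\[ x_C:=\sum_i\Bigl(\int_C\ch(j^*e_{x^i}^\vee)\,\ch(P)\,\td(C)\Bigr)\,x_i . \]
The coefficients are Euler characteristics of classes in $\Ktop(C)$, so $x_C\in\tL$. For $y\in\Lambda$, the class $e_y$ has rank $0$ and first Chern class $y$. Hence $(x_C,y)=-\int_Cj^*y$, that is,
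\[ \theta(x_C)=-j_*[C]\quad\hbox{in }\Lambda^\vee=H_2(X,\Z). \]
Now $\theta$ identifies $N/\Z v$ with the group of Hodge classes in $H_2(X,\Z)$. By Theorem~\ref{thm:MO}, the classes $x_C$ and $v$ generate $N$.
\end{proof}

\section{The lattice of integral Hodge classes}

\subsection{A model for $H^4(X,\Z)$}

To treat all dimensions together, we work in a ring where the classes $\kappa(x)$ are replaced by independent symbols $[x]$. Let $A=A_0\oplus A_1\oplus A_2$ be the commutative graded ring with
\[ A_0=\QQ,\qquad A_1=\Lambda_\QQ,\qquad A_2=\Sym^2\Lambda_\QQ\oplus\{[x]:x\in\tL_\QQ\}, \]
in which products of degree $\ge3$ are zero. Cup product and $[x]\mapsto\kappa(x)$ define a ring homomorphism
\[ \pi\colon A\to H^*(X,\QQ)/H^{\ge6}(X,\QQ). \]
For $f=f_0+f_1+f_2\in A$, put $f^\vee:=f_0-f_1+f_2$ and $c_2(f):=\frac12f_1^2-f_2$. If $\pi(f)$ is the Chern character of a class in $\Ktop(X)$, then $\pi(c_2(f))$ is its second Chern class.

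Set $K(x):=r(x)+\theta(x)+[x]$. By \eqref{eq:kappa}, the element $K(x)e^B$ maps to $\ch(e_x)$. Using \eqref{eq:c}, we find
\begin{equation}\label{eq:phi}
c_2\bigl(K(x)e^B\bigr)=\varphi_x-[x],\qquad\hbox{where}\quad
\varphi_x:=\tfrac12c(x)^2-c(x)B+\tfrac12r(x)B^2 .
\end{equation}
Since $\varphi_{x+y}-\varphi_x-\varphi_y=c(x)c(y)$, the set
\[ L:=\bigl\{\varphi_x+s-[x]\ :\ x\in\tL,\ s\in\Sym^2\Lambda\bigr\}\ \subset\ A_2 \]
is a subgroup. Theorem~\ref{thm:known}(ii) says that $\pi(L)=H^4(X,\Z)$.

\begin{definition}\label{def:standard}
An element of $A_2$ is \emph{standard} if it has the form
\[ u=\nu+\lambda q-[x],\qquad \nu\in\Sym^2\NS_\QQ,\quad\lambda\in\QQ,\quad x\in N_\QQ . \]
This expression is unique, and we write $\lambda=\lambda(u)$. We denote by $L^{\st}$ the group of standard elements of $L$. A class in $H^4(X,\QQ)$ is \emph{standard} if it is the image of a standard element.
\end{definition}

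\begin{lemma}\label{lem:standard}
Standard classes are Hodge classes. If $X$ has no real multiplication, every Hodge class in $H^4(X,\QQ)$ is standard.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:kappa}, the map $\pi\colon A_2\to H^4(X,\QQ)$ is a surjective morphism of polarizable Hodge structures. So it is surjective on Hodge classes. There are no non-zero Hodge classes in $\NS_\QQ\otimes T_\QQ$, and those in $\Sym^2T_\QQ$ correspond to the self-adjoint Hodge endomorphisms of $T_\QQ$. In the absence of real multiplication, the Hodge classes in $\Sym^2\Lambda_\QQ$ are therefore spanned by $\Sym^2\NS_\QQ$ and $q$.
\end{proof}

\begin{lemma}\label{lem:mu}
The elements
\[ \tilde c:=q-2[v]\qquad\hbox{and}\qquad\tilde\mu:=-\tfrac{m-1}2\,q-[v] \]
lie in $L^{\st}$. Their images under $\pi$ are $c_2(X)$ and $\mu$.
\end{lemma}

\begin{proof}
For $y\in\tL$, the value of the quadratic form $q+mB^2$ at $\theta(y)$ is
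\[ (y,y)-\frac{r(y)^2}m+m\Bigl(\frac{r(y)}m-(b,y)\Bigr)^2=(y,y)-2r(y)(b,y)+m(b,y)^2 . \]
This is an even integer, so $s_0:=\frac12(q+mB^2)$ lies in $\Sym^2\Lambda$. By \eqref{eq:phi}, we have $\varphi_v=\frac12m(m-1)B^2$ and $\varphi_{2v}=2c(v)^2-mB^2$. Hence
\[ \tilde\mu=\varphi_v-(m-1)s_0-[v],\qquad \tilde c=\varphi_{2v}+2s_0-2c(v)^2-[2v], \]
and both lie in $L$. The images are given by \eqref{eq:c2}.
\end{proof}

\begin{remark}
The integrality of $\mu$ is closely related to Markman's observation \cite{M2} that $c_2(X)$ is divisible by $2$ modulo $\Sym^2H^2(X,\Z)$.
\end{remark}

\subsection{Lifting integral classes}

Let $T':=T_\QQ\cap\Lambda^\vee$. This is the dual lattice of $\Lambda/\NS$, and it contains $T$. The following congruence will be used twice.

\begin{lemma}\label{lem:cong}
Suppose that $\varphi_x+s=\nu+\lambda q$, with $x\in\tL$, $s\in\Sym^2\Lambda$, $\nu\in\Sym^2\NS_\QQ$ and $\lambda\in\QQ$. Then $2\lambda\in\Z$, and
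\begin{equation}\label{eq:cong}
2\lambda\,t+(x,t)\,B+(B,t)\,c(x)\ \in\ \Lambda\qquad\hbox{for all }t\in T'.
\end{equation}
\end{lemma}

\begin{proof}
Define $\partial_t\colon\Sym^2\Lambda_\QQ\to\Lambda_\QQ$ by $\partial_t(yz)=(y,t)z+(z,t)y$. For $t\in T'$, we have $\partial_t\nu=0$, $\partial_tq=2t$ and $\partial_ts\in\Lambda$. Since $(x,t)=(c(x),t)-r(x)(B,t)$, formula \eqref{eq:phi} gives
\[ \partial_t\varphi_x=(c(x),t)\,c(x)-(x,t)\,B-(B,t)\,c(x). \]
The first term lies in $\Lambda$, and \eqref{eq:cong} follows.

As $T$ has rank at least $2$, there is a primitive $t\in T$ with $(x,t)=0$. For this $t$ we have $(B,t)\in\Z$. So \eqref{eq:cong} gives $2\lambda t\in\Lambda$, whence $2\lambda\in\Z$.
\end{proof}

\begin{lemma}\label{lem:lift}
Every standard class in $H^4(X,\Z)$ is the image of an element of $L^{\st}$.
\end{lemma}

\begin{proof}
Write the class as $\pi(u)$ with $u=\varphi_x+s-[x]\in L$. We have $\dim A_2=276+24=300$. If $n\ge4$, then $\pi$ is injective on $A_2$ by Theorem~\ref{thm:known}(iii), so $u$ is standard. If $n=3$, the kernel has dimension $1$. It is spanned by the standard element $\tilde c-\frac43q$, so $u$ is again standard.

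Let $n=2$. Then $\pi$ is injective on $\Sym^2\Lambda_\QQ$, and $\kappa$ takes values in $\QQ q$ by Lemma~\ref{lem:kappa}. Hence $\varphi_x+s$ satisfies the hypothesis of Lemma~\ref{lem:cong}. For $t\in T$, the congruence \eqref{eq:cong} reduces to $(x,t)B\in\Lambda$, which means that $(x,t)$ is even. By unimodularity $\tL/N$ is the dual lattice of $T$, so $x\in N+2\tL$. Since $\tL=\Lambda\oplus\Z b$ and $2b=v-2B$, we conclude that
\[ x-y\in N\quad\hbox{for some }y\in2\Lambda+\Z\cdot2B . \]
One of $y$ and $y-2B$ lies in $2\Lambda$, so $\varphi_y=\frac12y(y-2B)$ lies in $\Sym^2\Lambda$. Therefore $[y]\in L$. Moreover $\pi([y])=0$ by Lemma~\ref{lem:kappa}. Thus $u+[y]$ is a lift in $L^{\st}$.
\end{proof}

\subsection{Algebraic classes}

Let $k>0$ be the generator of the group $r(N)\subset\Z$, and choose $x_0\in N$ with $r(x_0)=k$. Then $N=\NS\oplus\Z x_0$. Put
\[ N_0:=\begin{cases} k\NS\oplus\,\Z\,kx_0&\hbox{if $k$ is odd},\\ k\NS\oplus\,\Z\,2kx_0&\hbox{if $k$ is even}.\end{cases} \]

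\begin{lemma}\label{lem:alg}
For every $x\in N_0$ there is an element $\nu-[x]\in L$, with $\nu\in\Sym^2\NS_\QQ$, whose image in $H^4(X,\Z)$ is algebraic.
\end{lemma}

\begin{proof}
Let $R$ be the set of $f\in A$ with $f_0\in\Z$, $f_1\in\Lambda$ and $c_2(f)\in L$. It contains $K(y)e^B$ for $y\in\tL$ and $e^\ell$ for $\ell\in\Lambda$, and it is stable under $f\mapsto f^\vee$. It is also stable under products, because
\[ c_2(fg)=f_0\,c_2(g)+g_0\,c_2(f)+\binom{f_0}2g_1^2+\binom{g_0}2f_1^2+(f_0g_0-1)f_1g_1 . \]
Hence, for $h\in\NS$, the three elements
\[ K(h)K(x_0)^\vee,\qquad K(x_0)K(x_0)^\vee,\qquad K(x_0)^ke^{-\theta(x_0)}=\bigl(K(x_0)e^B\bigr)^ke^{-c(x_0)} \]
belong to $R$. By Proposition~\ref{prop:realize}, their images under $\pi$ are the Chern characters of
\[ G_h\cdot G_{x_0}^\vee,\qquad G_{x_0}\cdot G_{x_0}^\vee,\qquad G_{x_0}^{\,k}\cdot(\det G_{x_0})^{-1}. \]
These classes are untwisted; for the last one, note that $G_{x_0}$ has rank $k$. So their second Chern classes are algebraic.

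Applying $c_2$ to the three elements above thus gives elements of $L$ with algebraic image. Since $r(h)=0$ and $\theta(x_0)\in\NS_\QQ$, they are congruent modulo $\Sym^2\NS_\QQ$ to
\[ -k[h],\qquad-2k[x_0],\qquad-k^k[x_0] \]
respectively. As $\gcd(2k,k^k)=k$ for odd $k$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:lattice}
Let $u\in L^{\st}$. Then $2\lambda(u)\in\Z$. If $\lambda(u)\in\Z$, then $\pi(u)$ is algebraic.
\end{proposition}

\begin{proof}
The first assertion is contained in Lemma~\ref{lem:cong}. For the second, we subtract a multiple of $\tilde c$ and so assume that $\lambda(u)=0$. Thus
\[ u=\varphi_x+s-[x]=\nu-[x],\qquad x\in N,\quad s\in\Sym^2\Lambda,\quad\nu\in\Sym^2\NS_\QQ . \]
We claim that $x\in N_0$.

An integer $j$ lies in $r(N)$ if and only if $\theta(y+jb)=y-jB$ lies in $\NS_\QQ$ for some $y\in\Lambda$. Hence $B$ has order $k$ in $\Lambda_\QQ/(\Lambda+\NS_\QQ)$. As $T'$ is dual to $\Lambda/\NS$, there is $t\in T'$ with
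\[ (B,t)=a/k,\qquad a\in\Z,\quad a\equiv1\pmod k . \]
Since $(x,t)=0$, the congruence \eqref{eq:cong} shows that $c(x)\in k\Lambda$. Also $r(x)\in k\Z$, so $x=c(x)+r(x)b$ lies in $k\tL\cap N=kN$. Write $x=k(h+jx_0)$ with $h\in\NS$ and $j\in\Z$. Then $r(x)=k^2j$.

Next we evaluate the quadratic form $\varphi_x+s=\nu$ at $t$. We have $\nu(t)=0$ and $s(t)\in\Z$. Using $(c(x),t)=r(x)(B,t)$, we get
\[ \varphi_x(t)=\tfrac12\,r(x)\bigl(r(x)-1\bigr)(B,t)^2=\tfrac12\,j\,(k^2j-1)\,a^2\ \in\ \Z . \]
If $k$ is even, then $a$ and $k^2j-1$ are odd, so $j$ is even. This proves the claim.

By Lemma~\ref{lem:alg}, we may now assume that $x=0$. Then $u\in\Sym^2\Lambda\cap\Sym^2\NS_\QQ$. This group is $\Sym^2\NS$, because $\NS$ is a direct summand of $\Lambda$. So $\pi(u)$ is a sum of intersections of divisors.
\end{proof}

\section{The integral Hodge conjecture in degree four}

\subsection{Proof of Theorem~\ref{thm:four}}

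We first record what the previous section gives for an arbitrary $X$.

\begin{theorem}\label{thm:standard}
Let $X$ be a hyperK\"ahler variety of K3$^{[n]}$ type. Then $\mu$ is an integral Hodge class, $2\mu$ is algebraic, and every standard class in $H^4(X,\Z)$ is congruent to $0$ or $\mu$ modulo algebraic classes. If $n\le3$, then $\mu$ is algebraic.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:mu}, we have $\mu=\pi(\tilde\mu)$ with $\tilde\mu\in L^{\st}$. As $m$ is even, $\lambda(\tilde\mu)\in\frac12+\Z$. The first sentence now follows from Lemma~\ref{lem:lift} and Proposition~\ref{prop:lattice}.

If $n=3$, then $\mu=\frac23q-2q=-c_2(X)$. If $n=2$, then $\mu=-\frac25q$. In that case the untwisted class $G_v\cdot G_v^\vee$ has second Chern class $-4\kappa(v)=\frac25q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
In degrees $0$, $2$ and $8$, all integral Hodge classes are algebraic. The same holds in degree $6$ by Theorem~\ref{thm:MO}. In degree $4$, a rational combination of $c_2(X)$ and of products of divisors is standard. If $X$ has no real multiplication, every Hodge class is standard by Lemma~\ref{lem:standard}. In both cases Theorem~\ref{thm:standard} applies.
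\end{proof}

\subsection{Proof of Theorem~\ref{thm:n}}

In view of Lemma~\ref{lem:standard} and Theorem~\ref{thm:standard}, only the following statement remains to be proved.

\begin{proposition}
If $X$ is a fine moduli space of stable sheaves on a K3 surface $S$, then $\mu$ is algebraic.
\end{proposition}

\begin{proof}
We may assume $n\ge4$, so that $\pi$ identifies $A_2$ with $H^4(X,\QQ)$. By Proposition~\ref{prop:lattice}, it suffices to find an algebraic standard class $u$ with $\lambda(u)\in\frac12+\Z$.

We take $M=X$, and we let $U$ be the class of a universal sheaf. Then $B=c_1(e_v)/m$ lies in $\NS_\QQ$. The isometry of Theorem~\ref{thm:known}(i) respects Hodge structures, so $T$ is the transcendental lattice of $S$. Consider the algebraic class
\[ G:=p_{X!}(\wedge^2U)=\tfrac12\,p_{X!}(U^2-\psi^2U), \]
where $\wedge^2$ and $\psi^2$ are the exterior square and the Adams operation in $K$-theory.

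Expand $U=\sum_iy_i\boxtimes e_{y^i}$, with dual bases $(y_i)$ and $(y^i)$ of $\tL_\QQ$ adapted to the decomposition $N_\QQ\oplus T_\QQ$. For $y\in T_\QQ$ and $z\in\tL_\QQ$, we have $\chi(yz)=(y,z)$ and $\chi(\psi^2y)=0$. Therefore
\[ G=\tfrac12\sum_{y_i\in T_\QQ}e_{y_i}\,e_{y^i}+G', \]
where $G'$ is a rational polynomial in the classes $e_z$ and $\psi^2e_z$ with $z\in N_\QQ$. By \eqref{eq:kappa}, we have $c_1(G')\in\NS_\QQ$, and $\ch_2(G')$ is standard with $\lambda=0$. The Chern character of the first term begins in degree $4$ with $\frac12\sum_{y_i\in T_\QQ}y_iy^i$, which is congruent to $\frac12q$ modulo $\Sym^2\NS_\QQ$. Hence $u=c_2(G)$ is standard, and $\lambda(u)=-\frac12$.
\end{proof}

\subsection{Some applications}\label{S:applications}

We begin with the cases where the hypothesis on real multiplication is automatic.

\begin{corollary}\label{cor:picard}
The integral Hodge conjecture holds for every hyperK\"ahler fourfold of K3$^{[2]}$ type of Picard number $4$, $6$, $10$, $12$, $16$, $18$, $20$ or $21$.
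\end{corollary}

\begin{proof}
For these Picard numbers, the rank $23-\rho(X)$ of $T$ is a prime. The self-adjoint Hodge endomorphisms of $T_\QQ$ form a totally real field \cite{Za}, whose degree divides this rank. If the degree were equal to the rank, the eigenspaces of this field in $T_{\mathbb R}$ would be lines. But the real plane underlying $H^{2,0}\oplus H^{0,2}$ lies in a single eigenspace. So $X$ has no real multiplication, and Theorem~\ref{thm:four} applies.
\end{proof}

Next, the proof yields generators. In Picard number $1$, we recover the lattice computed in \cite{Sh}.

\begin{corollary}\label{cor:gen}
Let $X$ be a hyperK\"ahler fourfold of K3$^{[2]}$ type with no real multiplication. The image of the cycle class map in $H^4(X,\Z)$ is generated by the products of two divisors, by $\frac13c_2(X)$, and by the classes
\[ \tfrac18\,w^2+\tfrac1{24}\,c_2(X),\qquad w\in\NS\cap\,(2\Lambda^\vee\setminus2\Lambda). \]
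\end{corollary}

\begin{proof}
Take any collection of elements $\nu-[x]\in L^{\st}$ whose components $x$ generate $N_0$. By the proof of Proposition~\ref{prop:lattice}, these elements generate $L^{\st}$ together with $\Sym^2\NS$, $\tilde c$ and $\tilde\mu$. Here $\mu=-\frac13c_2(X)$, and $k\in\{1,2\}$. The map $x\mapsto w=2\theta(x)$ is a bijection from $\{x\in N:r(x)=1\}$ onto the set of classes $w$ in the statement.

If $k=2$, this set is empty, and we take $x_0=v$. We use the elements $c_2(K(h)K(v)^\vee)$ and $c_2(K(v)K(v)^\vee)$. By Lemma~\ref{lem:kappa}, their images are $2h^2$ and $\frac13c_2(X)$.

If $k=1$, then $N_0=N$ is generated by the classes $x$ with $r(x)=1$. We use the elements $c_2(K(x)e^{-\theta(x)})=\frac12\theta(x)^2-[x]$. Their images are $\frac18w^2+\frac1{20}q=\frac18w^2+\frac1{24}c_2(X)$.
\end{proof}

\begin{remark}
In two classical families the generators have familiar representatives. On the variety of lines of a cubic fourfold, with $w$ the Pl\"ucker class, $\frac18w^2+\frac1{24}c_2(X)$ is the class of the surface of lines meeting a given line \cite{Sh}. On a double EPW sextic with polarization $h$, the fixed surface of the covering involution has class $5h^2-\frac13c_2(X)$ \cite{Fe}.
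\end{remark}

Finally, our results control unramified cohomology in degree $3$.

\begin{corollary}
Let $X$ be a hyperK\"ahler variety of K3$^{[n]}$ type with no real multiplication. The maximal divisible subgroup of $H^3_{\mathrm{nr}}(X,\QQ/\Z)$ has index at most $2$. It is the whole group if $n\le3$.
\end{corollary}

\begin{proof}
Colliot-Th\'el\`ene and Voisin \cite[Th\'eor\`eme~3.7]{CV} established an exact sequence
\[ 0\to H^3_{\mathrm{nr}}(X,\Z)\otimes\QQ/\Z\to H^3_{\mathrm{nr}}(X,\QQ/\Z)\to Z^4(X)_{\mathrm{tors}}\to0 . \]
The first group is divisible, and the last one is bounded by Theorem~\ref{thm:n}.
\end{proof}

\end{document}
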